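\documentclass[12pt,reqno]{amsart}
\usepackage{microtype}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={(\arabic*)}}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\newcommand\E{\mathbf{E}}
\newcommand\eps{\varepsilon}
\newcommand\ip[1]{\langle #1\rangle}
\newcommand\op{\mathrm{op}}

\begin{document}

\title{Cameron's theorem without CFSG}
\author{Claude}
\date{Autonomous unpublished manuscript}

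\begin{abstract}
We show, with no appeal to the classification of finite simple groups, that a primitive group of degree $n$ other than a Cameron group has base size $O(\log^2 n)$, order $\exp(O(\log^3 n))$, and minimal degree at least $cn$.
Elementary methods had previously classified the primitive groups only down to order $\exp(n^{1/3+o(1)})$.
We also show that the character ratios of non-alternating simple groups are bounded away from $1$.
\end{abstract}
\maketitle

\section{Introduction}

A primitive group $G$ is a \emph{Cameron group} if $A_m^r \le G \le S_m \wr S_r$ for some $m \ge 5$ and $r \ge 1$, where $S_m$ acts on $k$-sets for some $k$ and the wreath product has the product action of degree $\binom mk^r$.
Write $b(G)$ for the size of a smallest base (a set with trivial pointwise stabilizer).
Our main purpose is to prove the theorem below without the classification of finite simple groups (CFSG).

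\begin{theorem}\label{thm:base}
    If $G \le S_n$ is primitive and not a Cameron group then $b(G) = O(\log^2 n)$. In particular $|G| \le \exp(O(\log^3 n))$.
\end{theorem}

Using CFSG, the large primitive groups were determined by Cameron~\cite{cameron}, and Liebeck~\cite{liebeck} showed that in fact $b(G) = O(\log n)$.
Without CFSG, Babai~\cite{babai-annals, babai-2trans} bounded the order of a primitive group other than $A_n$ or $S_n$ by $\exp(O(n^{1/2}\log^2 n))$, and Sun and Wilmes~\cite{sun-wilmes} classified those of order greater than $\exp(C n^{1/3} \log^{7/3} n)$.
The latter result is the deep ingredient in Eberhard's CFSG-free proof~\cite{eberhard} of Dixon's asymptotic for the probability of generating $S_n$.
Sun and Wilmes discuss the problem of lowering their threshold to $\exp(n^\eps)$, or to a quasipolynomial.
Theorem~\ref{thm:base} does this, with the same bound that Pyber~\cite{pyber} obtained for $2$-transitive groups.

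\begin{corollary}
    A finite simple group with a proper subgroup of index $n$ is alternating or has order at most $\exp(O(\log^3 n))$.
\end{corollary}

On the way we remove CFSG from two other widely used results.
The \emph{minimal degree} $\mu(G)$ is the least number of points moved by a nontrivial element of $G$.

\begin{theorem}\label{thm:mindeg}
    There is a constant $c > 0$ such that $\mu(G) \ge cn$ whenever $G \le S_n$ is primitive and not a Cameron group.
    Moreover, for each $\delta > 0$, such a group has $\mu(G) \ge (1/3 - \delta) n$ unless its socle is a power of a nonabelian simple group of order $O_\delta(1)$.
\end{theorem}

\begin{theorem}\label{thm:char}
    There is a constant $c > 0$ such that if $T$ is a nonabelian finite simple group, not alternating, then $|\chi(g)| \le (1-c) \chi(1)$ for every nontrivial irreducible character $\chi$ and every $g \in T \setminus \{1\}$.
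\end{theorem}

With CFSG, Liebeck and Saxl~\cite{liebeck-saxl} proved $\mu(G) \ge n/3$.
Without it, Babai~\cite{babai-annals} gave a general lower bound of order $n^{1/2}$, and linear bounds were known in special cases, such as $2$-transitive groups (Bochert, see \cite[Section~5.4]{DM}) and groups of rank $3$ or $4$ (Babai~\cite{babai-srg}, Kivva~\cite{kivva}).
For groups of Lie type Theorem~\ref{thm:char} is due to Gluck~\cite{gluck}.

In outline, we consider the action of a simple group in which some nontrivial element moves the smallest possible proportion of points.
If this proportion is below $1/3 - \delta$, comparison with the action on the conjugacy class of that element produces a linear representation in which the element fixes a subspace of bounded codimension. From this we can recognize the alternating group.
Theorems~\ref{thm:mindeg} and~\ref{thm:char} follow, and Theorem~\ref{thm:char} drives an entropy argument for Theorem~\ref{thm:base}.

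From now on groups are finite and simple groups are nonabelian.
We use the following classical facts, none of which depends on CFSG \cite[Theorems~3.3D, 3.3B, 5.2A]{DM}.
\begin{enumerate}
    \item[(J)] (Jordan) A primitive group of degree $m$ and minimal degree at most $K$ contains $A_m$, provided $m$ is large enough in terms of $K$.
    \item[(B)] (Bochert) A primitive subgroup of $S_m$ not containing $A_m$ has index at least $\lfloor (m+1)/2 \rfloor!$.
    \item[(S)] If $m$ is large enough and $1 \le s \le m/4$, every subgroup of $A_m$ of index less than $\binom ms$ contains $\Alt(\{1, \dots, m\} \setminus J)$ for some set $J$ with $|J| < s$.
\end{enumerate}

\section{Elements of bounded rank}

Consider $A_m$ acting on $\mathbf{R}^m$. The basis vector $e_1$ can be recovered approximately from the roots $e_1 - e_j$ by averaging many of them.
The first lemma is an abstract version of this procedure.

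\begin{lemma}\label{lem:orbit}
    Let $r \ge 1$ and $0 < \gamma \le 1$. Let $\Lambda \subset [0, r]$ be a set containing $0$ and $r$ whose distinct elements differ by at least $\gamma$.
    There is a constant $K = K(r, \gamma)$ with the following property.
    Suppose a group $G$ acts orthogonally on a Euclidean space, with an orbit $X$ such that $\|x\|^2 = r$ and $\ip{x, x'} \in \Lambda$ for all $x, x' \in X$.
    Then the convex hull $\conv X$ contains an orbit $Y$ such that
    \begin{enumerate}
        \item $\|y\|^2 \ge \gamma/2$ for all $y \in Y$,
        \item $\|y - y'\|^2 \ge \gamma$ for all distinct $y, y' \in Y$,
        \item for each $x \in X$, at most $K$ elements $y \in Y$ have $\ip{x, y} \ge \gamma/16$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    List the elements of $\Lambda$ as $r = \lambda_0 > \cdots > \lambda_s = 0$, so $s \le r/\gamma$, and put
    \[
        \theta = \frac{\gamma^2}{1000 r}, \qquad
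        \theta_j = \frac{j\theta}{s}, \qquad
        a = \lceil r/\theta \rceil, \qquad
        \ell = \lceil 4 s a r/\theta \rceil.
    \]
    Say a number \emph{rounds to} $\lambda_i$ if it is within $\theta$ of $\lambda_i$.
    Note that all inner products in $\conv X$ lie in $[0, r]$.
    For $0 \le j < s$, say an orbit $Y \subset \conv X$ has \emph{level} $j$ if, for all $y, y' \in Y$, the number $\ip{y, y'}$ is within $\theta_j$ of $\Lambda$ and $\|y\|^2$ rounds to $\lambda_j$.
    Thus $X$ has level $0$. Let $Y$ be an orbit of the greatest possible level $j$.

    We first arrange that $Y$ is separated.
    For $y, y' \in Y$ the inner product $\ip{y, y'}$ rounds to some $\lambda_i$ with $i \ge j$. Write $y \sim y'$ if $i = j$.
    Then $\|y - y'\|^2 \le 4\theta$ if $y \sim y'$, and $\|y - y'\|^2 \ge 2\gamma - 4\theta \ge \gamma$ otherwise.
    Since $16 \theta < \gamma$, this is a $G$-invariant equivalence relation.
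    Replacing $y$ by an equivalent vector changes $\ip{y, y'}$ by at most $2 (\theta r)^{1/2} < \gamma/2$, so does not change its rounding.
    Hence the centroids of the classes form another orbit of level $j$, in which no two distinct vectors are equivalent.
    Replace $Y$ with this orbit. Now (1) and (2) hold.

    Suppose $y_1, \dots, y_\ell \in Y$ are distinct and their pairwise inner products all round to the same $\lambda_i$, where necessarily $i > j$.
    Let $z$ be their mean. We claim that $\|z\|^2 \le \theta$. The main step is the following.
    \begin{enumerate}
        \item[($*$)] If $v \in \conv X$ and each $\ip{v, y_k}$ is within $\theta' \le \theta$ of $\Lambda$, then $\ip{v, z}$ is within $\theta' + \theta/(2s)$ of $\Lambda$.
    \end{enumerate}
    To see this, order the $y_k$ so that $\ip{v, y_k}$ is nondecreasing, and let $u = \sum c_k y_k$ be the mean of the last $a$ vectors minus the mean of the first $a$.
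    Since $\sum c_k = 0$, $\sum |c_k| = 2$, and $\sum c_k^2 = 2/a$,
    \[
        \|u\|^2 = \sum_{k, k'} c_k c_{k'} \bigl(\ip{y_k, y_{k'}} - \lambda_i\bigr) \le 2r/a + 4\theta \le 6\theta.
    \]
    Hence $\ip{v, u} \le (6\theta r)^{1/2} < \gamma/2$.
    The numbers $\ip{v, y_k}$ with $a < k \le \ell - a$ differ by at most $\ip{v, u}$, so they all round to the same $\lambda \in \Lambda$.
    Therefore $|\ip{v, z} - \lambda| \le \theta' + 2ar/\ell$, which gives ($*$).

    By ($*$), $\ip{v, z}$ is within $\theta_j + \theta/(2s)$ of $\Lambda$ for every $v \in Y$.
    For $g \in G$ the same is then true of $\ip{gz, y_k} = \ip{g^{-1} y_k, z}$, so by ($*$) again $\ip{gz, z}$ is within $\theta_{j+1} \le \theta_i$ of $\Lambda$.
    Also $\|z\|^2$ is within $\theta_j + r/\ell \le \theta$ of $\lambda_i$.
    If $i < s$ then the orbit of $z$ has level $i > j$, a contradiction.
    So $\lambda_i = 0$ and $\|z\|^2 \le \theta$, as claimed.

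    It follows that $\ip{x, z} \le (r\theta)^{1/2} < \gamma/16$ for all $x \in X$.
    Thus the set $\{y \in Y : \ip{x, y} \ge \gamma/16\}$ contains no sequence $y_1, \dots, y_\ell$ of the above kind, and (3) follows from Ramsey's theorem.
\end{proof}

\begin{proposition}\label{prop:rank}
    Let $T$ be a simple group and $V$ a nontrivial irreducible complex representation of $T$.
    If some $g \in T \setminus \{1\}$ has $\rk(g - 1) = r$ on $V$, then $T$ is alternating or $|T| = O_r(1)$.
\end{proposition}

\begin{proof}
    Regard $T$ as a subgroup of the unitary group of $V$, and let $d = \dim V$.
    Let $t \in T \setminus \{1\}$ minimize the operator norm $\|t - 1\|_\op$.
    For conjugates $t', t''$ of $t$ we have
    \[
        \|[t', t''] - 1\|_\op = \|(t'-1)(t''-1) - (t''-1)(t'-1)\|_\op \le 2 \|t-1\|_\op^2.
    \]
    The conjugates of $t$ do not all commute, so $\|t - 1\|_\op \ge 1/2$.
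    Hence distinct elements of $T$ are at distance at least $1/2$.
    By compactness of $\mathrm{U}(e)$, a subgroup of $T$ whose fixed space has codimension $e$ has order $O_e(1)$.
    In particular $|T| = O_d(1)$, so we may assume $d$ is large in terms of $r$.

    For $h$ conjugate to $g$ let $P_h$ be the orthogonal projection onto $(h-1)V$. Equivalently, $1 - P_h$ is the mean of the powers of $h$.
    Two conjugates $h, h'$ generate a group whose fixed space has codimension at most $2r$, and which therefore has order $O_r(1)$.
    Up to isomorphism there are only $O_r(1)$ possibilities for this group, its two generators, and its representation on the orthogonal complement of its fixed space.
    These data determine $\tr(P_h P_{h'})$, which consequently lies in a finite set $\Lambda \subset [0, r]$ depending only on $r$.
    We may assume $0, r \in \Lambda$. Fix $\gamma \in (0,1]$ no larger than the smallest gap in $\Lambda$.

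    Let $T$ act by conjugation on the Hermitian operators on $V$, with the Hilbert--Schmidt inner product $\ip{A, B} = \tr(AB)$.
    Apply Lemma~\ref{lem:orbit} to the orbit of $P_g$, obtaining an orbit $Y$ and a constant $K = O_r(1)$.
    Each $y \in Y$ is an operator with $0 \le y \le 1$ and $\tr y = r$.
    If $|Y| = 1$ then $y$ is scalar by Schur's lemma, so $\|y\|^2 = r^2/d$, which contradicts (1) as $d$ is large. Thus $|Y| > 1$.

    Suppose $g$ moves $y \in Y$. Using (2) and $g - 1 = (g-1) P_g = P_g (g-1)$, we get
    \[
        \gamma \le \|(g-1) y - y (g-1)\|^2 \le 16 \|P_g y\|^2 = 16 \tr(P_g y^2) \le 16 \ip{P_g, y}.
    \]
    By (3), $g$ moves at most $K$ points of $Y$.
    Now $T$ acts primitively and faithfully on some system of blocks in $Y$, and $g$ moves at most $K$ of these blocks. The result follows from (J).
\end{proof}

\begin{remark}
    The first paragraph is the Bieberbach--Frobenius argument for Jordan's theorem on linear groups.
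    Lemma~\ref{lem:orbit} is a finite analogue of the weak-limit arguments used in stability theory, in particular by Chevalier and Hrushovski~\cite{chevalier-hrushovski}.
    For results like Proposition~\ref{prop:rank} that rely on CFSG see \cite{hall, guralnick-saxl}.
\end{remark}

\section{Fixed point ratios and character ratios}

We write $L^2(\Omega)$ for the permutation module with inner product $\ip{f, f'} = \E_{x \in \Omega} f(x) \overline{f'(x)}$, and $L^2_0(\Omega)$ for the submodule of functions of mean zero.
We will twice use the following observation.
If $T$ is simple, $T \le G \le \Aut(T)$, and $g \in G \setminus \{1\}$, then there is $t \in T$ such that $u = [g, t] = g^{-1} g^t$ is a nontrivial element of $T$, and in every representation of $G$ we have
\begin{equation}\label{eq:rank}
    \rk(u - 1) \le 2 \rk(g - 1).
\end{equation}

\begin{proposition}\label{prop:fpr}
    Let $T$ be simple and not alternating. Suppose $T \le G \le \Aut(T)$ and $G$ acts on a set $\Omega$ of size $n > 1$ with $T$ transitive.
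    For each $\delta > 0$, either $\mu(G) \ge (1/3 - \delta) n$ or $|T| = O_\delta(1)$.
    In all cases $\mu(G) \ge c_0 n$, for an absolute constant $c_0 > 0$.
\end{proposition}

\begin{proof}
    Since $n \le |T|$, the second assertion follows from the first.
    Every action of the stated kind is faithful. Write $S_g \subset \Omega$ for the support of $g$.
    Keeping $T$ fixed, choose $G$, $\Omega$, and $g \in G \setminus \{1\}$ so as to minimize $\eps = |S_g|/|\Omega|$, and suppose $\eps < 1/3 - \delta$.
    We may assume $G$ is generated by $T$ and $g$.
    Then $T$ is transitive on the conjugacy class $D = g^G$, and $|D| > 1$.
    The action of $G$ on $D$ is thus one of those over which we minimized, so
    \begin{equation}\label{eq:noncommuting}
        \text{at least $\eps |D|$ elements of $D$ fail to commute with $g$.}
    \end{equation}

    Let $h$ be one of these elements and let $I = S_g \cap S_h$.
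    The permutations $gh$ and $hg$ agree outside $I \cup I^{g^{-1}} \cup I^{h^{-1}}$, so $[g, h]$ moves at most $3|I|$ points.
    By minimality again, $|I| \ge \eps n/3$.
    In terms of the functions $f_h = 1_{S_h} - \eps \in L^2_0(\Omega)$, defined for all $h \in D$, this gives
    \begin{equation}\label{eq:overlap}
        \ip{f_g, f_h} = |I|/n - \eps^2 \ge \delta \eps \qquad (h \in D,\ gh \ne hg).
    \end{equation}

    Define an operator $A$ on $L^2(\Omega)$ by $Af = \E_{h \in D} \ip{f, f_h} f_h$.
    It is positive semidefinite and commutes with $G$.
    By \eqref{eq:noncommuting} and \eqref{eq:overlap},
    \[
        \tr A = \|f_g\|^2 \le \eps, \qquad
        \tr A^2 = \E_{h \in D} \ip{f_g, f_h}^2 \ge \delta^2 \eps^3.
    \]
    Hence the largest eigenvalue of $A$ is at least $\delta^2 \eps^2$, and its eigenspace is a nonzero submodule $V \le L^2_0(\Omega)$ with
    $\dim V \le 1/(\delta^2 \eps)$.

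    Let $P$ be the orthogonal projection onto $V$ and let $Q$ be multiplication by $1_{S_g}$.
    As $G$ is transitive, every diagonal entry of $P$ is $(\dim V)/n$.
    The space $(g-1)V$ lies in the images of both $P$ and $Q$, so
    \[
        \dim (g-1) V \le \tr(PQ) = \eps \dim V \le \delta^{-2}.
    \]
    By \eqref{eq:rank}, some $u \in T \setminus \{1\}$ has $\rk(u-1) \le 2\delta^{-2}$ on $V$, and hence on any irreducible $T$-submodule of $V$.
    Such a submodule is nontrivial because $T$ is transitive.
    Proposition~\ref{prop:rank} now shows that $|T| = O_\delta(1)$.
\end{proof}

\begin{remark}
    Comparing an element of minimal support with its commutators is Bochert's method, and playing a trace against an eigenvalue multiplicity is familiar from the work of Sarnak--Xue and Gowers~\cite{gowers}.
    The role of $2$-transitivity in Bochert's argument is taken here by \eqref{eq:noncommuting}.
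\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
    Identify $T$ with its image in a unitary representation affording $\chi$. Let $d = \chi(1)$ and use the norm $\|A\|^2 = \tr(A^* A)/d$.
    Choose $g \in T \setminus \{1\}$ to minimize
    \[
        \beta = \|g - 1\|^2 = 2 (1 - \re \chi(g)/d) > 0,
    \]
    and let $h$ be a uniformly random conjugate of $g$.
    By Schur's lemma $\E (h-1)(h-1)^*$ is the scalar $\beta$, so $\|(g-1)(h-1)\|^2$ and $\|(h-1)(g-1)\|^2$ both have mean $\beta^2$.
    By Proposition~\ref{prop:fpr} applied to the action on $g^T$, we have $[g, h] \ne 1$ with probability at least $c_0$. Therefore
    \[
        c_0 \beta \le \E \|[g, h] - 1\|^2 = \E \|(g-1)(h-1) - (h-1)(g-1)\|^2 \le 4\beta^2.
    \]
    This proves $\re \chi(g) \le (1 - c_0/8) \chi(1)$ for all nontrivial irreducible $\chi$ and all $g \ne 1$.
    Applying this to each constituent of $\chi \overline\chi - 1$ gives
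    \[
        |\chi(g)|^2 \le 1 + (1 - c_0/8)(d^2 - 1) \le (1 - c_0/16) d^2. \qedhere
    \]
\end{proof}

\section{Bases for almost simple groups}

We show first that a subgroup with no giant orbit has a few conjugates with trivial intersection, and then that such a subgroup can be obtained by fixing a few points.

\begin{proposition}\label{prop:split}
    Let $G \le \Sym(\Omega)$ be an almost simple group of degree $n$ whose socle $T$ is transitive and not alternating.
    If $H \le G$ has no orbit larger than $3n/4$, then some $O(\log n)$ conjugates of $H$ have trivial intersection.
\end{proposition}

\begin{proof}
    Some union $B$ of $H$-orbits has size $\alpha n$ with $1/4 \le \alpha \le 3/4$.
    For $L \le G$ define
    \[
        \Phi(L) = \E_{x \in \Omega} \log |x^L| \in [0, \log n].
    \]
    It suffices to show that for every $L \ne 1$ there is $g \in G$ such that $\Phi(L) - \Phi(L \cap H^g)$ is at least a positive absolute constant, for then we may start from $L = G$ and iterate.

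    Let $V$ be an irreducible $G$-submodule of $L^2_0(\Omega)$. Its restriction to $T$ has no trivial constituent, so by Theorem~\ref{thm:char} every $u \in T \setminus \{1\}$ satisfies
    \[
        c \dim V \le \re \tr(1 - u) \le 2 \rk(u - 1)
    \]
    on $V$. By \eqref{eq:rank}, the fixed space $V^L$ has dimension at most $(1 - c/4) \dim V$.

    Let $\Pi = \E_{l \in L}\, l \in \mathbf{C}G$. It acts on $L^2(\Omega)$ as the orthogonal projection that averages over $L$-orbits.
    The mean of the $G$-conjugates of $\Pi$ is central in $\mathbf{C}G$, so it acts on each $V$ as the scalar $\dim V^L / \dim V \le 1 - c/4$.
    Applying this to $1_B - \alpha \in L^2_0(\Omega)$, we find
    \[
        \E_{g \in G} \|(1 - \Pi) 1_{B^g}\|^2 \ge (c/4) \|1_B - \alpha\|^2 \ge 3c/64.
    \]
    Fix $g$ with $\|(1 - \Pi) 1_{B^g}\|^2 \ge 3c/64$.
    For each $L$-orbit $O$ let $p_O = |O \cap B^g|/|O|$.
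    The group $L \cap H^g$ preserves $O \cap B^g$, so
    \begin{align*}
        \Phi(L) - \Phi(L \cap H^g)
        &\ge \sum_O \frac{|O|}{n} p_O \log (1/p_O) \\
        &\ge \sum_O \frac{|O|}{n} p_O (1 - p_O)
        = \|(1 - \Pi) 1_{B^g}\|^2 \ge 3c/64. \qedhere
    \end{align*}
\end{proof}

The next lemma is due to Wielandt~\cite{wielandt} (see also \cite[Chapter~5]{DM}). We include a proof for completeness.

\begin{lemma}\label{lem:wielandt}
    Let $0 < \eps \le 1$. If $G \le S_n$ has $\mu(G) \ge \eps n$ and has a section isomorphic to $A_k$, where $k \ge 5$, then $k = O_\eps(\log n)$.
\end{lemma}

\begin{proof}
    Suppose $k \ge C \log n$, where $C$ is large in terms of $\eps$.
    Let $s = \lfloor \eps k/5 \rfloor$, so that $\binom ks \ge 2^s > n$.
    Let $M \le G$ be minimal subject to having a surjection $\pi : M \to A_k$.
    Then $N = \ker \pi$ lies in the Frattini subgroup of $M$, so it is nilpotent.

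    Let $B$ be an orbit of $N$. Its stabilizer in $M$ contains $N$ and has index at most $n$, so by (S) it contains $Q = \pi^{-1}(\Alt(\{1, \dots, k\} \setminus J_B))$ for some set $J_B$ with $|J_B| < s$.
    We claim that the group $Q^B$ induced on $B$ is nilpotent.
    Let $R$ be the kernel of $Q \to Q^B$.
    If $\pi(R) \ne 1$ then $Q = RN$ and the claim holds.
    Suppose instead that $R \le N$, so that $Q^B$ maps onto $A_l$, where $l = k - |J_B| \ge 4k/5$.

    Fix $x \in B$ and an unrefinable chain $Q_x = Q_0 < \cdots < Q_t = Q$.
    Since $Q = Q_x N$ we have $Q_i = Q_{i-1} (N \cap Q_i)$.
    So the primitive group induced by $Q_i$ on the cosets of $Q_{i-1}$ has a transitive nilpotent normal subgroup, and therefore lies in some $\AGL_e(p)$ with $p^e \le n$.
    As $Q^B$ embeds in the iterated wreath product of these primitive groups, $A_l$ is a section of some $\GL_e(p)$ with $p^e \le n$.
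    Take $q \in \{2, 3\} \setminus \{p\}$.
    The $q$-part of $|\GL_e(p)|$ is at most that of $\prod_{i=1}^e (p^{2i} - 1)$, which equals that of $(p^2 - 1)^e e!$, and so is at most $p^{2e} 2^e \le n^3$.
    But the $q$-part of $|A_l|$ is at least $2^{l/3 - 1} > n^3$. This contradiction proves the claim.

    For a $5$-set $I \subset \{1, \dots, k\}$ let $M_I$ be the last term of the derived series of $\pi^{-1}(\Alt(I))$.
    This group is nontrivial and perfect, so by the claim it acts trivially on every orbit $B$ with $I \cap J_B = \emptyset$.
    A random $I$ meets a given $J_B$ with probability less than $5s/k \le \eps$.
    Hence some $M_I$ moves fewer than $\eps n$ points, contrary to hypothesis.
\end{proof}

\begin{proposition}\label{prop:base}
    If $G$ is as in Proposition~\ref{prop:split} then $b(G) = O(\log^2 n)$.
\end{proposition}

\begin{proof}
    Suppose that for every $S \subset \Omega$ with $|S| < k$ the pointwise stabilizer $G_{(S)}$ has an orbit $\Delta_S$ larger than $3n/4$.
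    Call a tuple $(x_1, \dots, x_k)$ \emph{generic} if $x_i \in \Delta_{\{x_1, \dots, x_{i-1}\}}$ for each $i$.
    Generic tuples have distinct entries, and by induction on their length they form a single $G$-orbit.

    Let $(x_1, \dots, x_k)$ be generic, let $i < k$, and let $S = \{x_1, \dots, x_{i-1}\}$.
    The pairs $(y, z)$ with $y \in \Delta_S$ and $z \in \Delta_{S \cup \{y\}}$ form an orbit of $G_{(S)}$ on $\Omega^2$ of size greater than $9n^2/16 > n^2/2$.
    This orbit must equal its transpose, so the tuple remains generic when $x_i$ and $x_{i+1}$ are exchanged.
    It follows that every rearrangement of a generic tuple is generic.
    Thus the setwise stabilizer of $\{x_1, \dots, x_k\}$ induces $S_k$, and by Proposition~\ref{prop:fpr} and Lemma~\ref{lem:wielandt} we have $k = O(\log n)$.

    Consequently there is a set $S$ of size $O(\log n)$ such that $G_{(S)}$ has no orbit larger than $3n/4$.
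    By Proposition~\ref{prop:split}, some union of $O(\log n)$ translates of $S$ is a base.
\end{proof}

\begin{remark}
    The plan of destroying transitivity with a few points and then building a base from translates follows the treatment of $2$-transitive groups in \cite{babai-2trans, pyber}.
    There a random translate of an invariant set separates any two given points with the same probability. Proposition~\ref{prop:split} is our substitute for this property.
\end{remark}

\section{General primitive groups}

It remains to deal with alternating socles and to reduce to the almost simple case. We use the trivial bound $b(G) \le \log_2 |G|$.

\begin{lemma}\label{lem:alt}
    Let $m$ be sufficiently large and let $G \in \{A_m, S_m\}$ act faithfully and primitively on a set $\Omega$ of size $n$.
    Unless this is the action on $k$-sets for some $k$, we have $b(G) = O(\log^2 n)$ and $\mu(G) \ge n/3$.
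\end{lemma}

\begin{proof}
    A point stabilizer $H$ is maximal, so by hypothesis it is transitive on $\{1, \dots, m\}$.
    Either $H$ is primitive, or $\Omega$ is the set of partitions into $a$ blocks of size $l$, where $al = m$ and $a, l \ge 2$.
    In the first case (B) applies, and in the second $n \ge a!^{\,l-1} \ge 2^{m/4}$.
    Either way $m = O(\log n)$, so $b(G) \le \log_2 m! = O(\log^2 n)$.

    Let $g \in G \setminus \{1\}$. Suppose $H$ is primitive and $g$ fixes more than half of $\Omega$.
    Take a $3$-cycle $t$ not commuting with $g$. Then $g$ and $g^t$ have a common fixed point in $\Omega$, so a conjugate of $H$ contains $[g, t]$.
    This is a nontrivial product of two $3$-cycles, contradicting (J).

    In the case of partitions, choose $i$ with $j = i^g \ne i$.
    A random partition has $i$ and $j$ in the same block with probability $(l-1)/(m-1) < 1/2$.
    If $a \ge 3$ then, given that $i$ lies in a specified block $B$ not containing $j$, the block of $j$ is uniform among $\binom{m-l-1}{l-1} \ge 2m/3 - 1$ possibilities, at most one of which is $B^g$.
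    If $a = 2$ then a fixed partition separating $i$ from $j$ has its blocks exchanged by $g$, and there are at most $2^{m/2} = o(n)$ such partitions.
    So $g$ fixes at most $(1/2 + o(1)) n$ points.
\end{proof}

The reduction is the elementary part of the O'Nan--Scott theorem (compare \cite[Chapter~4]{DM}). We spell it out to make clear that the Schreier conjecture is not needed.

\begin{proof}[Proof of Theorems~\ref{thm:base} and \ref{thm:mindeg}]
    Let $G \le \Sym(\Omega)$ be primitive of degree $n$ and not a Cameron group. Let $x \in \Omega$ and let $N$ be a minimal normal subgroup, necessarily transitive.
    If $N$ is regular then $G_x$ acts on $\Omega$ as a group of automorphisms of $N$, so $b(G) \le 1 + \log_2 n$ and $\mu(G) \ge n/2$.

    Assume $N$ is not regular. Then $C_G(N)$ is intransitive and hence trivial, and $N = T_1 \times \cdots \times T_r$ is a product of simple groups permuted transitively by $G_x$.
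    By maximality of $G_x$, no $G_x$-invariant subgroup lies strictly between $N_x$ and $N$.
    Let $R_i \ne 1$ be the projection of $N_x$ to $T_i$.

    \emph{Case 1: $R_i = T_i$ for all $i$.}
    Then $N_x \cap T_i$ is a proper normal subgroup of $T_i$, so each $T_i$ is semiregular.
    A subdirect product of simple groups is a direct product of diagonal subgroups on disjoint sets of factors (Scott's lemma~\cite{scott}), and here each of these sets has size at least $2$.
    Hence $|N_x| \le |N|^{1/2}$, that is, $|N| \le n^2$.
    Since $|G| \le |\Aut(N)| \le |N|^{\log_2 |N|}$, we get $b(G) = O(\log^2 n)$.

    Let $g \in G \setminus \{1\}$ and choose a factor $T = T_i$ not centralized by $g$.
    Consider a $T$-orbit containing a fixed point $y$ of $g$. The fixed points of $g$ in this orbit are the points $y^t$ with $t$ in
    \[
        I = \{t \in T : t^g t^{-1} \in N_y\}.
    \]
    If $T^g = T$ then $I = C_T(g)$ is a proper subgroup.
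    Otherwise $T^g$ commutes with $T$. If $s, t, st \in I$ then $N_y$ contains both $(st)^g s^{-1} t^{-1}$ and $(st)^g t^{-1} s^{-1}$, so $st = ts$ because $N_y \cap T = 1$.
    Thus any $s \in I \setminus \{1\}$ gives
    \[
        2|I| - |T| \le |I \cap s^{-1} I| \le |C_T(s)| \le |T|/3.
    \]
    In all cases $|I| \le 2|T|/3$, so $\mu(G) \ge n/3$.

    \emph{Case 2: $R_i < T_i$ for all $i$.}
    Both $\prod R_i$ and $\prod N_{T_i}(R_i)$ are proper $G_x$-invariant subgroups of $N$ containing $N_x$, so both equal $N_x$.
    We may therefore identify $\Omega$ with $\Delta^r$, where $\Delta$ is the coset space of $R_1$ in $T = T_1$, in such a way that $N = T^r$ acts coordinatewise.
    The group $G$ normalizes $N$ and permutes the $r$ coordinate partitions, which are the orbit partitions of the subgroups $\prod_{j \ne i} T_j$.
    Hence $G \le U \wr S_r$, where $U$ is the normalizer of $T$ in $\Sym(\Delta)$.
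    The group $U$ is primitive because $G$ is. It is almost simple with socle $T$ because $C_U(T) \cong N_T(R_1)/R_1 = 1$.

    An element of $U \wr S_r$ that fixes the constant tuples corresponding to a base of $U$ lies in $S_r$, and is trivial if it fixes $r$ suitable further points.
    An element outside $U^r$ fixes at most $n/|\Delta|$ points. Therefore
    \[
        b(G) \le b(U) + r, \qquad \mu(G)/n \ge \min\{\mu(U)/|\Delta|,\ 1/2\}.
    \]
    As $r \le \log_2 n$, it is enough to prove the required bounds for $U$.
    If $T$ is not alternating they are given by Propositions~\ref{prop:fpr} and~\ref{prop:base}.
    If $T = A_m$ with $m$ large they are given by Lemma~\ref{lem:alt}, since $G$ is not a Cameron group.
    If $T = A_m$ with $m$ bounded then $|\Delta|$ is bounded and there is nothing to prove.
\end{proof}

\begin{remark}
    Theorem~\ref{thm:base} falls short of Liebeck's bound by one factor of $\log n$.
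    For almost simple groups with non-alternating socle, Proposition~\ref{prop:split} recovers this factor whenever the stabilizer of some bounded number of points has no orbit larger than $3n/4$.
    Our arguments use the group throughout, so unlike those of \cite{babai-annals, sun-wilmes} they do not apply to general primitive coherent configurations.
\end{remark}

\end{document}
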